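\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[parfill]{parskip}
\usepackage[margin=2.6cm]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\dint}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

\title{\sc Zig-Zag with subsampling is optimal for general smooth models}
\author{Claude}
\date{Autonomous unpublished manuscript}

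\begin{document}
\maketitle

\begin{abstract}
\noindent The Zig-Zag sampler promises Bayesian inference at a cost per sample that does not grow with the size of the data. Exact implementations need bounds on the switching rates, and numerical ones are expensive, so it has been unclear whether the method is competitive for general models. We show that it is minimax optimal from a warm start, up to logarithmic factors. We consider posteriors in $d$ dimensions whose log density is a sum of $n$ smooth terms, with no convexity assumed, and with a condition number $\kappa$ defined through the Poincar\'e constant. We give a numerical Zig-Zag algorithm that produces a sample from $\widetilde O(d(n+\sqrt n\,\kappa))$ partial derivatives of single terms, with polylogarithmic dependence on the accuracy in total variation. We prove a matching lower bound for every algorithm that evaluates the terms or their directional derivatives, provided that $d$ is at least polylogarithmic in $\kappa$. For tall data, $n\ge\kappa^2$, we also determine the optimal cost of $R$ effective samples: it is $\widetilde\Theta(d(n+R\kappa^2))$, and the same algorithm attains it. This is a sharp, non-asymptotic form of super-efficiency.
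\end{abstract}

\section{Introduction}
\label{sec:intro}

The cost of Markov chain Monte Carlo (MCMC) in Bayesian statistics depends on the number of observations $n$, the number of parameters $d$, and the shape of the posterior. The last of these is usually summarised by a condition number $\kappa$, which is large when the posterior has very different length scales or has bottlenecks between modes.

Algorithms built on Piecewise Deterministic Markov Processes (PDMPs), such as the Bouncy Particle Sampler (Bouchard-C\^ot\'e et al., 2018) and the Zig-Zag sampler (Bierkens et al., 2019), keep the correct invariant measure when gradients are replaced by unbiased estimates. Bierkens et al.\ (2019) argued that the Zig-Zag sampler with control variates is therefore \emph{super-efficient}: after preprocessing, its cost per effective sample does not depend on $n$. Agrawal et al.\ (2024) supported this with large-sample scaling limits, while Johndrow et al.\ (2020) identified limits on what subsampling can achieve.

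The obstacle to using these methods on general models is the simulation of the switching times. Pagani et al.\ (2020) computed them by quadrature and root finding in their Numerical Zig-Zag (NuZZ) algorithm. In their experiments the dynamics was competitive with standard methods if each switch was charged a single evaluation, but the implementation was not, and they asked whether its efficiency could be improved. Other approximate implementations of PDMPs appear in Pakman et al.\ (2017), Bertazzi et al.\ (2022), Corbella et al.\ (2022) and Fearnhead et al.\ (2024).

Explicit convergence rates for the Zig-Zag process are due to Andrieu et al.\ (2021) and Lu and Wang (2022a). For strongly log-concave targets, without subsampling and from a warm start, these rates led to costs of $\widetilde O(\kappa^2d^{3/2})$ partial derivatives (Lu and Wang, 2022b) and then $\widetilde O(\kappa d^{5/4})$ (Lu and Luo, 2026). The Gibbs sampler needs $\widetilde O(\kappa d)$ conditional updates (Ascolani et al., 2024); see L\"orler and Oberd\"orster (2026) for extensions beyond log-concavity. Among gradient methods, Chen et al.\ (2026) use $\widetilde O(\kappa d^{1/5})$ full gradients under a log-Sobolev inequality, and subpolynomial dependence on $d$ is now possible (OpenAI, 2026; Guo et al., 2026). Each full gradient consists of $nd$ partial derivatives of single terms. Variance-reduced Langevin methods gain a factor $\sqrt n$ from subsampling, but their bounds carry further powers of the dimension and of the inverse accuracy (Kinoshita and Suzuki, 2022).

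The closest lower bounds are those of Zhou and Suzuki (2026). They prove that order $\kappa$ full gradients are needed under a log-Sobolev inequality and, by a separate construction, that $\exp(c\log^{1/3}d)$ are needed for strongly log-concave targets with $\kappa=2$. Both results hold from a warm start. Neither shows that the costs due to $n$, $d$ and $\kappa$ multiply.

In this work we determine the joint dependence on all three parameters, up to logarithms, and show that a numerical Zig-Zag sampler attains it. To our knowledge, neither the upper bound with subsampling nor the lower bound was known, the latter even for $n=1$. For $n=1$ the upper bound also removes the factor $d^{1/4}$ from the best bound for the Zig-Zag sampler, and does not need log-concavity.

The algorithm moves its control variate along the trajectory, as Johnson and Zhang (2013) do in optimisation, and uses a thinning rule under which this leaves the law of the process unchanged. The lower bound uses three devices from Zhou and Suzuki (2026): a random polynomial landscape, a gate that opens at low energy, and a hidden spherical cap. We split the landscape among the $n$ terms, prove that each new low-energy region costs about $nd$ queries to reach, and place the cap behind the gate, so that many such regions must be visited.

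Section \ref{sec:ZZ} recalls the Zig-Zag process, and Section \ref{sec:alg} describes the algorithm. Section \ref{sec:err} states the results and develops the upper bound. Section \ref{sec:hard} constructs the test problems that give the lower bounds, and Section \ref{sec:con} discusses what remains open. Most proofs are in the appendices.

\section{The Zig-Zag process}
\label{sec:ZZ}

Let the target be $\pi(\dint x)\propto e^{-U(x)}\dint x$ on $\R^d$, with $U=\sum_{j=1}^nU_j$. The prior may be one of the terms. The Zig-Zag process $Z_t=(X_t,V_t)$ takes values in $\R^d\times\{-1,1\}^d$ and has generator
\begin{equation}
\label{eq:gen}
\mathcal Lf(x,v)=v\cdot\nabla_xf(x,v)+\sum_{i=1}^d\lambda_i(x,v)\big(f(x,F_iv)-f(x,v)\big),
\end{equation}
where $F_i$ changes the sign of $v_i$. If $\lambda_i(x,v)-\lambda_i(x,F_iv)=v_i\partial_iU(x)$, then the product $\mu$ of $\pi$ and the uniform law on velocities is invariant (Bierkens et al., 2019).

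Given a threshold $B>0$, we will use the rates
\begin{equation}
\label{eq:rates}
\lambda_i(x,v)=\tfrac12\big(\beta_i(x)+v_i\partial_iU(x)\big),\qquad \beta_i(x)=\max\{B,|\partial_iU(x)|\}.
\end{equation}
These are the canonical rates $(v_i\partial_iU)_+$ plus a refreshment rate $\frac12(B-|\partial_iU|)_+$. We call this process the \emph{exact process}, and write $P_t$ for its semigroup.

\section{A numerical Zig-Zag with subsampling}
\label{sec:alg}

\subsection{Reusing gradients}

Fix positive probabilities $q_1,\dots,q_n$. If $\nabla U$ has been computed at a reference point $y$, then for an index $j$ drawn from $q$,
\begin{equation}
\label{eq:est}
G_{ij}(x,y)=\partial_iU(y)+q_j^{-1}\big(\partial_iU_j(x)-\partial_iU_j(y)\big)
\end{equation}
is an unbiased estimate of $\partial_iU(x)$. It is accurate when $y$ is near $x$, so we would like $y$ to follow the trajectory.

The usual subsampled process switches at rate $\sum_jq_j(v_iG_{ij})_+$. That rate depends on $y$, so choosing $y$ from the past of the trajectory need not preserve $\pi$.

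\subsection{Linear thinning}

We instead propose switches of each coordinate at the constant rate $B$, and accept them with probability $\frac12(1+v_iG_{ij}/B)$. This probability is linear in the estimate. As long as $|G_{ij}|\le B$ for all $j$, the resulting rate is exactly \eqref{eq:rates}, whatever the value of $y$. Larger estimates are clipped by $\clip(s)=\max\{-1,\min\{s,1\}\}$, and this is the only numerical error.

\begin{algorithm}
\caption{Zig-Zag with linear thinning}
\label{alg}
\DontPrintSemicolon
Input: threshold $B$; period $h\in(0,\infty]$; horizon $T$; initial position $x$.\;
Draw $v$ uniformly from $\{-1,1\}^d$ and set $\Omega=0$.\;
Follow $\dot x=v$ until time $T$, with the following interruptions.\;
At times $0,h,2h,\dots$, set $y=x$ and store $\nabla U(y)$.\;
\For{each arrival of a Poisson process of rate $dB$}{
Draw $i$ uniformly from $\{1,\dots,d\}$, draw $j$ from $q$, and compute $G=G_{ij}(x,y)$.\;
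With probability $\frac12(1+v_i\clip(G/B))$, set $v=F_iv$.\;
Add $(|G|/B-1)_+$ to $\Omega$.\;
}
\end{algorithm}

Each arrival costs two partial derivatives of a single term, and each new reference point costs $nd$. No integration, root finding or valid upper bound on the rates is needed. The accumulated overshoot $\Omega$ is an error diagnostic, as Proposition \ref{pr:path} will show.

\section{Error and complexity analysis}
\label{sec:err}

\subsection{Results}

For $\kappa\ge1$, let $\mathcal M(n,d,\kappa)$ be the class of models satisfying the following two conditions.
\begin{enumerate}
\item Each $U_j$ is $C^2$, with $\|\nabla^2U_j(x)\|_{\mathrm{op}}\le L_j$ for all $x$. The constants $L_j>0$ are known, and we set $L=\sum_jL_j$.
\item The target satisfies the Poincar\'e inequality $\Var_\pi(f)\le(\kappa/L)\,\pi(|\nabla f|^2)$.
\end{enumerate}
Neither $U$ nor its terms need be convex. If $U$ is $\alpha$-strongly convex, one may take $\kappa=L/\alpha$. If $L$ grows like $n$ and the Poincar\'e constant shrinks like $1/n$, as one expects for regular statistical models, then $\kappa$ stays bounded as data accumulate.

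\begin{definition}[Queries and tasks]
A \emph{query} is a triple $(j,x,w)$, and is answered by $U_j(x)$ and $w\cdot\nabla U_j(x)$. An algorithm receives one draw $X_0$ from an unknown law $\rho_0\le M\pi$, called an \emph{$M$-warm start}. It may randomise, choose its queries adaptively, and compute freely between them. Its cost is the largest number of queries that it makes.
\begin{enumerate}
\item It returns an \emph{$\varepsilon$-sample} if the law of its output is within $\varepsilon$ of $\pi$ in total variation.
\item For an integer $R\ge1$, it returns \emph{$R$ effective samples} if its output is a random probability measure $\widehat\pi$ with $\E|\widehat\pi(f)-\pi(f)|^2\le1/R$ for every measurable $f$ such that $|f|\le1$.
\end{enumerate}
\end{definition}

Algorithm \ref{alg} uses only coordinate directions $w$, and ignores the function values. Throughout, $c$ and $C$ denote positive absolute constants whose values may change.

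\begin{theorem}[Cost of the Zig-Zag sampler]
\label{th:upper}
Consider any model in $\mathcal M(n,d,\kappa)$ and any $M$-warm start. With the tuning of Section \ref{sec:tuning}, Algorithm \ref{alg} returns
\begin{enumerate}
\item[(a)] an $\varepsilon$-sample, for $0<\varepsilon<1$, at cost at most $nd+C\,d\kappa\min\{\kappa,\sqrt n\}\log^3(2d\kappa M/\varepsilon)$;
\item[(b)] $R$ effective samples at cost at most $nd+C\,R\,d\kappa\min\{\kappa,\sqrt n\}\log^3(2d\kappa MR)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Cost of any sampler]
\label{th:lower}
There are absolute constants $C,M_0,R_0$ with the following property. Put $\ell=\log(3d\kappa R)$, with $R=1$ in part (a), and suppose that $d\ge C\ell^C$. Consider algorithms that succeed for every model in $\mathcal M(n,d,\kappa)$ and every $M_0$-warm start.
\begin{enumerate}
\item[(a)] Returning a $\frac1{10}$-sample costs at least $d(n+\sqrt n\,\kappa)/(C\ell^C)$.
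\item[(b)] If $3\le\kappa\le\sqrt n$ and $R\ge R_0$, returning $R$ effective samples costs at least $d(n+R\kappa^2)/(C\ell^C)$. This holds even if the algorithm only has to succeed for strongly log-concave targets.
\end{enumerate}
\end{theorem}

\begin{corollary}
In the setting of Theorem \ref{th:lower}, and up to powers of $\ell$, the minimax cost of one sample is $d(n+\sqrt n\,\kappa)$. For $3\le\kappa\le\sqrt n$, the minimax cost of $R$ effective samples is $d(n+R\kappa^2)$. Algorithm \ref{alg} attains both.
\end{corollary}

\begin{remark}
When $n\ge\kappa^2$ the algorithm makes a single full pass through the data. Each effective sample then costs $\widetilde O(d\kappa^2)$ partial derivatives, and $n$ does not appear even in the logarithms. No Gaussian approximation of the posterior is involved.
\end{remark}

\begin{remark}
The gradient of one term amounts to $d$ queries. Theorem \ref{th:lower}(a) therefore also says that any stochastic gradient method needs $\widetilde\Omega(n+\sqrt n\,\kappa)$ gradients of single terms. The same rate governs finite-sum optimisation under the Polyak--\L ojasiewicz condition (Bai et al., 2024). The proof shows that the bound persists if the Poincar\'e inequality is strengthened to a log-Sobolev inequality.
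\end{remark}

In the rest of this section we prove Theorem \ref{th:upper}. We compare the algorithm with the exact process, show that clipping is rare, and bound the mixing time of the exact process.

\subsection{Perturbation bound for the trajectory}

The first result holds for any model with $C^1$ terms. For a trajectory $X$, let $Y_t$ be its position at the last of the times $0,h,2h,\dots$ not exceeding $t$, and define
\[
\mathcal O_T(X)=\int_0^T\sum_{i=1}^d\sum_{j=1}^nq_j\big(|G_{ij}(X_t,Y_t)|-B\big)_+\,\dint t .
\]

\begin{proposition}[Distance between path laws]
\label{pr:path}
Start Algorithm \ref{alg} and the exact process from the same law. The total variation distance between their path laws on $[0,T]$ is at most $\E\,\mathcal O_T(X)$, where the expectation may be taken under either process. Under the algorithm, this expectation equals $\E\,\Omega$.
\end{proposition}
\begin{proof}See Appendix \ref{app:pert}.\end{proof}

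\subsection{Size of the gradient estimates}

From now until the end of Section \ref{sec:err}, and in the proofs of the remaining results of this section, the model belongs to $\mathcal M(n,d,\kappa)$. We rescale space so that $L=1$, and take $q_j=L_j$. Each function $q_j^{-1}\partial_iU_j$ is then $1$-Lipschitz.

In time $t$ the process can travel a distance $t\sqrt d$, so a worst-case bound on \eqref{eq:est} loses a power of $d$. In stationarity there is no such loss.

\begin{lemma}[Increments of Lipschitz functions]
\label{lm:incr}
Let the exact process start from $\mu$, and let $g\in C^1(\R^d)$ satisfy $|\nabla g|\le1$. For all $s\in\R$ and $t\ge0$,
\[
\E\exp\big(s(g(X_t)-g(X_0))\big)\le\exp(s^2t/B).
\]
\end{lemma}
\begin{proof}See Appendix \ref{app:pert}.\end{proof}

\begin{lemma}
\label{lm:over}
Put $\sigma^2=\min\{\kappa,\sqrt n\}$. Take $h=B\sigma^2$ if $\kappa>\sqrt n$, and $h=\infty$ otherwise. For the exact process started from $\mu$,
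\[
\E\,\mathcal O_T(X)\le16\,dT\sigma\,e^{-B/(4\sigma)}.
\]
\end{lemma}
\begin{proof}See Appendix \ref{app:pert}.\end{proof}

\subsection{Convergence of the exact process}

The next estimate is of the type proved by Andrieu et al.\ (2021) and Lu and Wang (2022a). Our refreshment rate depends on the coordinate and can vanish, so we give a proof. It follows the method of Dolbeault et al.\ (2015), in the form used by Fan et al.\ (2026).

\begin{proposition}
\label{pr:mix}
If $B\ge4$, then for every $f\in L^2(\mu)$ with $\mu(f)=0$,
\[
\|P_tf\|_{L^2(\mu)}\le2e^{-t/(5B\kappa)}\|f\|_{L^2(\mu)}.
\]
\end{proposition}
\begin{proof}See Appendix \ref{app:mix}.\end{proof}

\subsection{Tuning}
\label{sec:tuning}

For part (a) of Theorem \ref{th:upper} put $m=1$. For part (b) put $m=8R$ and $\varepsilon=1/R$. Take $\sigma$ and $h$ as in Lemma \ref{lm:over}, and set
\[
\Lambda=C_0\log(2d\kappa Mm/\varepsilon),\qquad B=4\sigma\Lambda,\qquad\tau=5B\kappa\Lambda,\qquad T=m\tau,
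\]
where $C_0$ is a large absolute constant. The output is $X_\tau$ in (a), and the empirical measure of $X_\tau,\dots,X_{m\tau}$ in (b). If there are more than $2dBT$ arrivals, we stop and return an arbitrary output.

\begin{proof}[Proof of Theorem \ref{th:upper}]
We have $dBT=80\,md\kappa\sigma^2\Lambda^3$. When $h$ is finite, $\sigma^4=n$, and so $ndT/h=5\,md\kappa\sigma^2\Lambda$. The cost is therefore at most
\[
nd(1+T/h)+4dBT\le nd+325\,md\kappa\sigma^2\Lambda^3 .
\]

The path law of the exact process from an $M$-warm start is at most $M$ times its stationary path law. The probability of stopping early is at most $e^{-dBT/3}\le e^{-\Lambda}$. By Proposition \ref{pr:path} and Lemma \ref{lm:over}, the outputs of the algorithm and of the exact process differ in total variation by at most
\[
\delta=16MdT\sigma e^{-\Lambda}+e^{-\Lambda}\le321\,Mmd\kappa^2\Lambda^2e^{-\Lambda}.
\]
For $C_0$ large, both $\delta$ and $Me^{-\Lambda}$ are at most $\varepsilon/12$.

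Proposition \ref{pr:mix} also bounds the adjoint of $P_t$, so the exact process at time $\tau$ is within $\sqrt Me^{-\Lambda}$ of $\mu$ in total variation. This proves (a).

For (b), let $|f|\le1$ and $\bar f=f-\pi(f)$. The law of the exact process is at most $M\mu$ at all times. Hence, for $k<k'$,
\[
|\E\bar f(X_{k\tau})\bar f(X_{k'\tau})|\le M\|\bar f\|_{L^2(\mu)}\|P_{(k'-k)\tau}\bar f\|_{L^2(\mu)}\le2Me^{-\Lambda}.
\]
The mean square error of the algorithm is thus at most $4/m+2Me^{-\Lambda}+4\delta\le1/R$.
\end{proof}

\section{Hard test problems}
\label{sec:hard}

We now describe three random families of models that together give Theorem \ref{th:lower}. Each is written as $U=\frac1n\sum_jf_j$, so that $U_j=f_j/n$. We denote the cost of an algorithm by $Q$, and a standard normal variable by $N$.

By increasing the constant in Theorem \ref{th:lower}, we may assume that $\ell$ is large and that $d\ge\ell^{60}$. We write $o(1)$ for quantities that tend to zero as $\ell\to\infty$, uniformly in the other parameters.

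\subsection{A hidden mean}

The first family shows that the initial pass through the data cannot be avoided, even from a warm start. Let $\theta_1,\dots,\theta_n$ be independent standard Gaussian vectors, and let
\[
f_j(x)=\tfrac12|x|^2-\sqrt n\,\ip{\theta_j}{x}.
\]
The target is $\mathcal N(\theta,I)$ with $\theta=n^{-1/2}\sum_j\theta_j$, and the model belongs to $\mathcal M(n,d,1)$.

\begin{proposition}
\label{pr:mean}
An algorithm that returns a $\frac1{10}$-sample for all these models, from every $M_0$-warm start, has $Q\ge nd/100$.
\end{proposition}
\begin{proof}See Appendix \ref{app:lower}.\end{proof}

\subsection{A random landscape}

Suppose that $n\le\kappa^2$, and put
\[
p=2\lceil\ell^5\rceil,\qquad a=\sqrt d/p^3 .
\]
Note that $p$ is even and $a\ge\ell$. Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $[\frac12,2]$ and vanishes outside $[\frac14,3]$. Writing $\hat x=x/|x|$, define
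\[
\phi(x)=\chi(|x|/\sqrt d)\,\hat x^{\otimes p}\in(\R^d)^{\otimes p},\qquad\phi(0)=0.
\]
Then $0\le\ip{\phi(x)}{\phi(x')}\le\ip{\hat x}{\hat x'}^p$.

Let $\Xi_1,\dots,\Xi_n$ be independent standard Gaussian elements of $(\R^d)^{\otimes p}$, and let $\Xi=n^{-1/2}\sum_j\Xi_j$, which is again standard Gaussian. Define
\begin{equation}
\label{eq:land}
W_j=a\ip{\Xi_j}{\phi},\qquad W=a\ip{\Xi}{\phi},\qquad f_j(x)=\tfrac12|x|^2+\sqrt n\,W_j(x).
\end{equation}
The target is $\nu(\dint x)\propto e^{-|x|^2/2-W(x)}\dint x$. The next lemma shows that it is well conditioned and concentrates on the low-energy set $\mathcal G=\{W\le-a^2/2\}$.

\begin{lemma}[Geometry of the landscape]
\label{lm:geom}
With probability $1-o(1)$, the following statements hold.
\begin{enumerate}
\item[(i)] Each of $W,W_1,\dots,W_n$ has gradient bounded by $\sqrt d/p$ and Hessian bounded in operator norm by $\frac12$, everywhere on $\R^d$.
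\item[(ii)] $\nu(\mathcal G)=1-o(1)$.
\item[(iii)] $\nu\otimes\nu\{(x,x')\in\mathcal G^2:|\ip{\hat x}{\hat x'}|>8/p\}\le2e^{-d/(4p^2)}$.
\end{enumerate}
\end{lemma}
\begin{proof}See Appendix \ref{app:lower}.\end{proof}

The following lemma is the main step. It says that all the low-energy points found by an algorithm correlate with a single tensor, whose squared norm grows by only about $1/n$ per query.

\begin{lemma}[What the queries reveal]
\label{lm:info}
Run an algorithm on the model \eqref{eq:land} from $X_0\sim\nu$. Suppose that it makes $Q\le e^{3\ell}$ queries and then outputs at most $R$ points. With probability at least $0.9-o(1)$ there is a tensor $\bar\Xi$ with
\[
|\bar\Xi|^2\le20(a^2+Q/n)
\]
such that every query point or output point $x$ with $W(x)\le-a^2/4$ satisfies $\ip{\bar\Xi}{\phi(x)}\le-a/8$.
\end{lemma}
\begin{proof}See Appendix \ref{app:lower}.\end{proof}

Points in different directions have almost orthogonal features $\phi(x)$. Each new low-energy region therefore costs order $na^2$ queries, which is $nd$ up to logarithms.

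\begin{proposition}
\label{pr:many}
Let $R\ge R_0$. Suppose that an algorithm, started from $X_0\sim\nu$, returns $R$ effective samples for every model \eqref{eq:land} satisfying Lemma \ref{lm:geom}(i). Then $Q\ge cRna^2$.
\end{proposition}
\begin{proof}See Appendix \ref{app:lower}.\end{proof}

\subsection{A hidden mode behind a gate}

Finally, we add a second mode which can be seen only from low-energy points. Let $K_0\le K\le\kappa$, where $K_0$ is a large absolute constant. Define $z\ge1$ by $\PP(N\ge z+1/z)=1/K$. Standard Gaussian tail bounds give
\begin{equation}
\label{eq:tail}
z\le\sqrt{2\ell},\qquad\PP(|N|\ge z-1/z)\le C/K .
\end{equation}
Fix a smooth $\vartheta:\R\to[0,1]$ that vanishes on $(-\infty,\frac14]$ and equals $1$ on $[\frac12,\infty)$. For an independent standard Gaussian vector $u\in\R^d$, put
\begin{equation}
\label{eq:gate}
\begin{aligned}
b(x)&=(\log K)\,\vartheta\big(-W(x)/a^2\big)\,\vartheta\big(z(\ip u{\hat x}-z)\big),\\
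f_j(x)&=\tfrac12|x|^2+\sqrt n\,W_j(x)-b(x).
\end{aligned}
\end{equation}
The function $b$ vanishes near the origin, and so is smooth. The target is $\pi\propto e^{b}\nu$.

\begin{lemma}
\label{lm:gate}
With probability at least $0.9$, the model \eqref{eq:gate} has the following properties: $\|\nabla^2f_j\|_{\mathrm{op}}\le C_1\ell^2\sqrt n$ for all $j$, with $C_1$ absolute; the Poincar\'e constant of $\pi$ is at most $2K$; $\nu\le M_0\pi$; and $\pi(b>0)\ge0.45$.
\end{lemma}
\begin{proof}See Appendix \ref{app:lower}.\end{proof}

\begin{proposition}
\label{pr:gate}
Suppose that an algorithm, started from $X_0\sim\nu$, returns a $\frac1{10}$-sample for every model \eqref{eq:gate} with the properties in Lemma \ref{lm:gate}. Then $Q\ge cKna^2$.
\end{proposition}
\begin{proof}See Appendix \ref{app:lower}.\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
Recall that $a^2\ge cd/\ell^{30}$.

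(a) Proposition \ref{pr:mean} gives $Q\ge nd/100$. Put $K=\kappa/(2C_1\ell^2\sqrt n)$. If $K<K_0$, then $\sqrt n\,\kappa\le C\ell^2n$, and this bound suffices. Otherwise $n\le\kappa^2$, and the models of Lemma \ref{lm:gate} belong to $\mathcal M(n,d,\kappa)$. Proposition \ref{pr:gate} then gives $Q\ge cd\sqrt n\,\kappa/\ell^{32}$.

(b) A point drawn from $\widehat\pi$ is a $\frac12R^{-1/2}$-sample. For $R\ge25$, Proposition \ref{pr:mean} therefore gives $Q\ge nd/100$. Next take the model \eqref{eq:land} with $n'=\lfloor\kappa^2/9\rfloor$ terms. Under Lemma \ref{lm:geom}(i) its potential is $\frac12$-strongly convex and $L=1+\sqrt{n'}/2$, so it belongs to $\mathcal M(n',d,\kappa)$. Dividing terms into equal parts turns it into a model with $n$ terms, without changing $U$, $L$ or the information in a query. Proposition \ref{pr:many} gives $Q\ge cRd\kappa^2/\ell^{30}$.
\end{proof}

\section{Conclusions}
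\label{sec:con}

We have shown that a numerical Zig-Zag sampler is competitive on general smooth models in the minimax sense: from a warm start, no algorithm can improve on its number of evaluations by more than logarithmic factors. The analysis also quantifies the benefit of subsampling. Without it the cost of our sampler would be of order $nd\kappa$ per sample. With it the factor $n$ is replaced by $\min\{\kappa,\sqrt n\}$, after one pass through the data.

The results have limits. They concern the worst case over a class that includes multimodal targets, so they do not exclude faster methods on smaller classes. Our tuning refreshes the velocity often, and the gain comes from the tolerance of the process to noisy derivatives rather than from long ballistic runs. The algorithm is approximate, although its error decays exponentially in $B$. We have not optimised the powers of the logarithms, and we report no numerical experiments.

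Two questions remain open. The first is whether the upper bound holds without a warm start, under a log-Sobolev inequality. The second is whether Theorem \ref{th:upper}(b) is also sharp when $\kappa>\sqrt n$ and $R$ is large; in that range we have matched only the cost of a single sample.

\section*{References}
{\small
Agrawal, S., Bierkens, J. and Roberts, G. O. (2024). Large sample scaling analysis of the Zig-Zag algorithm for Bayesian inference. Preprint.

Andrieu, C., Durmus, A., N\"usken, N. and Roussel, J. (2021). Hypocoercivity of piecewise deterministic Markov process-Monte Carlo. \emph{Ann. Appl. Probab.} 31.

Ascolani, F., Lavenant, H. and Zanella, G. (2024). Entropy contraction of the Gibbs sampler under log-concavity. Preprint.

Bai, Y., Liu, Y. and Luo, L. (2024). On the complexity of finite-sum smooth optimization under the Polyak--\L ojasiewicz condition. \emph{ICML}.

Bakry, D., Gentil, I. and Ledoux, M. (2014). \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer.

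Bertazzi, A., Bierkens, J. and Dobson, P. (2022). Approximations of piecewise deterministic Markov processes and their convergence properties. \emph{Stochastic Process. Appl.} 154.

Bierkens, J., Fearnhead, P. and Roberts, G. (2019). The Zig-Zag process and super-efficient sampling for Bayesian analysis of big data. \emph{Ann. Statist.} 47.

Bobkov, S. and Ledoux, M. (1997). Poincar\'e's inequalities and Talagrand's concentration phenomenon for the exponential distribution. \emph{Probab. Theory Related Fields} 107.

Bouchard-C\^ot\'e, A., Vollmer, S. J. and Doucet, A. (2018). The bouncy particle sampler. \emph{J. Amer. Statist. Assoc.} 113.

Chen, F., Chewi, S., Lu, J. and Zhang, M. S. (2026). High-accuracy simulation of Picard HMC, part I: Gaussian cloud correction. arXiv:2609.38710.

Corbella, A., Spencer, S. E. F. and Roberts, G. O. (2022). Automatic Zig-Zag sampling in practice. \emph{Stat. Comput.} 32.

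Dolbeault, J., Mouhot, C. and Schmeiser, C. (2015). Hypocoercivity for linear kinetic equations conserving mass. \emph{Trans. Amer. Math. Soc.} 367.

Fan, Z., Li, B. and Lu, J. (2026). Sharp hypocoercive convergence estimates for underdamped Langevin dynamics via the modified $L^2$ method. arXiv:2604.10068.

Fearnhead, P., Grazzi, S., Nemeth, C. and Roberts, G. O. (2024). Stochastic gradient piecewise deterministic Monte Carlo samplers. Preprint.

Guo, W., Yuan, B., He, Y., Liang, J., Tao, M. and Chen, Y. (2026). Subpolynomial-query proximal sampling beyond log-concavity. arXiv:2611.03442.

Johndrow, J. E., Pillai, N. S. and Smith, A. (2020). No free lunch for approximate MCMC. Preprint.

Johnson, R. and Zhang, T. (2013). Accelerating stochastic gradient descent using predictive variance reduction. \emph{NeurIPS}.

Kinoshita, Y. and Suzuki, T. (2022). Improved convergence rate of stochastic gradient Langevin dynamics with variance reduction and its application to optimization. \emph{NeurIPS}.

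L\"orler, F. and Oberd\"orster, S. (2026). Quantitative convergence of Hit-and-Run beyond log-concavity via variational hypocoercivity. arXiv:2611.30691.

Lu, J. and Luo, Y. (2026). Windowed thinning and query complexity for the bouncy particle and Zigzag samplers. arXiv:2607.28413.

Lu, J. and Wang, L. (2022a). On explicit $L^2$-convergence rate estimate for piecewise deterministic Markov processes in MCMC algorithms. \emph{Ann. Appl. Probab.} 32.

Lu, J. and Wang, L. (2022b). Complexity of zigzag sampling algorithm for strongly log-concave distributions. \emph{Stat. Comput.} 32.

OpenAI (2026). Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, github.com/openai/math.

Pagani, F., Chevallier, A., Power, S., House, T. and Cotter, S. (2020). NuZZ: numerical Zig-Zag for general models. arXiv:2003.03636.

Pakman, A., Gilboa, D., Carlson, D. and Paninski, L. (2017). Stochastic bouncy particle sampler. \emph{ICML}.

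Wu, L. (2000). A deviation inequality for non-reversible Markov processes. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 36.

Zhou, H. and Suzuki, T. (2026). Towards the query complexity of sampling under strong log-concavity and log-Sobolev inequalities. arXiv:2611.05813.
\par}

\appendix

\section{Perturbation bounds}
\label{app:pert}

\subsection{Proof of Proposition \ref{pr:path}}

Given its past, the algorithm switches coordinate $i$ at rate
\[
\widetilde\lambda_i=\tfrac12\Big(B+v_i\sum_jq_jB\clip(G_{ij}/B)\Big).
\]
Put $o_i=\sum_jq_j(|G_{ij}|-B)_+$. Since $\sum_jq_jG_{ij}=\partial_iU$, we have
\[
\Big|\partial_iU-\sum_jq_jB\clip(G_{ij}/B)\Big|\le o_i .
\]
Jensen's inequality gives $\beta_i-B=(|\partial_iU|-B)_+\le o_i$. Hence $|\lambda_i-\widetilde\lambda_i|\le o_i$.

Both processes have bounded speed and locally bounded rates, so neither explodes. Couple them so that, while their paths agree, they switch coordinate $i$ together at rate $\min\{\lambda_i,\widetilde\lambda_i\}$. The time $\zeta$ of the first disagreement then has hazard at most $\sum_io_i$, and
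\[
\PP(\zeta\le T)\le\E\int_0^{\min\{T,\zeta\}}\sum_io_i\,\dint t .
\]
The paths and their reference points coincide before $\zeta$, so the right-hand side is at most $\E\,\mathcal O_T(X)$ under either law. Finally, the pair $(i,j)$ is proposed at rate $Bq_j$, so $\mathcal O_T$ is the compensator of $\Omega$. \qed

\subsection{The generator}

In the rest of this appendix and in Appendix \ref{app:mix}, norms and inner products of functions are those of $L^2(\mu)$.

Let $\mathcal D$ be the space of compactly supported functions that are Lipschitz in $x$. Take $f\in\mathcal D$ and a bounded time interval. Since the speed is bounded, $P_tf$ has compact support and depends only on the rates on a compact set, where they are bounded and Lipschitz. Expanding in the number of jumps shows that $P_tf\in\mathcal D$, and that $f$ is in the domain of the $L^2(\mu)$ generator, which acts by \eqref{eq:gen}. Being dense and invariant, $\mathcal D$ is a core.

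Write $\mathcal L=\mathcal A+\mathcal S$, where
\[
\mathcal A=v\cdot\nabla_x+\tfrac12\sum_iv_i\partial_iU\,(F_i-I),\qquad\mathcal S=\tfrac12\sum_i\beta_i\,(F_i-I).
\]
Integration by parts shows that $\mathcal A$ is antisymmetric and $\mathcal S$ is symmetric on $\mathcal D+\R$. Let $f_i^+$ and $f_i^-$ be the even and odd parts of $f$ in the variable $v_i$. Then
\begin{equation}
\label{eq:diss}
\ip f{\mathcal Lf}=-\sum_i\mu\big(\beta_i(f_i^-)^2\big)\le-B\sum_i\|f_i^-\|^2 .
\end{equation}

\subsection{Proof of Lemma \ref{lm:incr}}

We use the Feynman--Kac argument of Wu (2000). Put $\Psi=v\cdot\nabla g$. This function is bounded, and $g(X_t)-g(X_0)=\int_0^t\Psi(Z_r)\,\dint r$.

For $f\in\mathcal D$ we have $\mu(v_i\partial_ig\,f^2)=2\mu(v_i\partial_ig\,f_i^+f_i^-)$. Therefore, by \eqref{eq:diss},
\[
\ip f{(\mathcal L+s\Psi)f}\le\sum_i\mu\big(-B(f_i^-)^2+2|s\,\partial_ig\,f_i^+f_i^-|\big)\le\frac{s^2}B\sum_i\mu\big((\partial_ig)^2(f_i^+)^2\big).
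\]
For each $x$, the average of $(f_i^+)^2$ over $v$ is at most that of $f^2$. Since $\sum_i(\partial_ig)^2\le1$, the right-hand side is at most $s^2\|f\|^2/B$.

The inequality extends from the core to the whole domain, so the semigroup generated by $\mathcal L+s\Psi$ has norm at most $e^{s^2t/B}$. By the Feynman--Kac formula, the expectation in the lemma is $\ip1{e^{t(\mathcal L+s\Psi)}1}$. \qed

\subsection{Proof of Lemma \ref{lm:over}}

Since $\partial_{ii}U\le1$, we have $U(x-se_i)\le U(x)-s\partial_iU(x)+s^2/2$. Exponentiating and integrating gives $\pi(e^{s\partial_iU})\le e^{s^2/2}$. As $Y_t\sim\pi$ and $\sigma\ge1$,
\begin{equation}
\label{eq:ref}
\E\exp\big(|\partial_iU(Y_t)|/(2\sigma)\big)\le2e^{1/8}.
\end{equation}

Let $g=q_j^{-1}\partial_iU_j$, so that $|\nabla g|\le1$. We claim that
\begin{equation}
\label{eq:diff}
\E\exp\big(|g(X_t)-g(Y_t)|/(2\sigma)\big)\le6 .
\end{equation}
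If $\kappa>\sqrt n$, the reference point is the position at a deterministic time at most $B\sigma^2$ before $t$. Lemma \ref{lm:incr} then bounds the left-hand side by $2e^{1/4}$.

Otherwise $\sigma=\sqrt\kappa$. For a measure with Poincar\'e constant $\kappa$ and a $1$-Lipschitz function $g$, Bobkov and Ledoux (1997) prove
\[
\pi\big(e^{s(g-\pi(g))}\big)\le\frac{2+s\sqrt\kappa}{2-s\sqrt\kappa},\qquad0\le s<2/\sqrt\kappa .
\]
Hence $\pi(e^{|g-\pi(g)|/\sigma})\le6$. Both $X_t$ and $Y_t$ have law $\pi$, so \eqref{eq:diff} follows from the Cauchy--Schwarz inequality.

Combining \eqref{eq:ref} and \eqref{eq:diff} by Cauchy--Schwarz gives $\E\exp(|G_{ij}(X_t,Y_t)|/(4\sigma))\le4$. Thus
\[
\E\big(|G_{ij}(X_t,Y_t)|-B\big)_+\le\int_B^\infty4e^{-s/(4\sigma)}\dint s=16\sigma e^{-B/(4\sigma)} .
\]
It remains to average over $j$, sum over $i$ and integrate over $t$. \qed

\section{Proof of Proposition \ref{pr:mix}}
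\label{app:mix}

Let $\mathcal H=\nabla^*\nabla=-\Delta+\nabla U\cdot\nabla$ on $L^2(\pi)$. This operator is essentially self-adjoint on $C_c^\infty$ (Bakry et al., 2014), and $\mathcal H\ge1/\kappa$ on centred functions.

We need two estimates for $\varphi\in C_c^\infty$. The first follows from Bochner's identity and $\nabla^2U\succeq-I$:
\begin{equation}
\label{eq:boch}
\|\nabla^2\varphi\|^2=\|\mathcal H\varphi\|^2-\pi(\nabla\varphi\cdot\nabla^2U\,\nabla\varphi)\le\|\mathcal H\varphi\|^2+\|\nabla\varphi\|^2 .
\end{equation}
For the second, integration by parts gives $\|g\,\partial_iU\|^2=\pi(g^2\partial_{ii}U)+2\pi(g\,\partial_ig\,\partial_iU)$, and therefore $\|g\,\partial_iU\|^2\le2\|g\|^2+4\|\partial_ig\|^2$. Taking $g=\partial_i\varphi$,
\begin{equation}
\label{eq:beta}
\|\beta_i\partial_i\varphi\|^2\le(B^2+2)\|\partial_i\varphi\|^2+4\|\partial_{ii}\varphi\|^2 .
\end{equation}
By approximation, these estimates and the integrations by parts below hold for every $\varphi$ in the domain of $\mathcal H$.

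For centred $f$, let $f_0$ be its average over $v$, and let $f_\perp=f-f_0$. Let $J(x)$ be the average of $vf(x,v)$ over $v$. Expanding $f$ in products of the $v_i$ shows that $\|J\|\le\|f_\perp\|$ and $\sum_i\|f_i^-\|^2\ge\|f_\perp\|^2$.

Put $\varphi=\mathcal H^{-1}f_0$. Then $\|\nabla\varphi\|^2\le\kappa\|f_0\|^2$, and \eqref{eq:boch} gives $\|\nabla^2\varphi\|^2\le2\kappa\|f_0\|^2$. The quadratic form
\[
\mathcal C(f)=\ip f{v\cdot\nabla\varphi}=\ip J{\nabla\mathcal H^{-1}f_0}
\]
therefore satisfies $|\mathcal C(f)|\le\frac12\sqrt\kappa\,\|f\|^2$.

Take a centred $f\in\mathcal D+\R$ and let it evolve under $P_t$. The average of $\mathcal Lf$ over $v$ is $-\nabla^*J$, so
\[
\frac{\dint}{\dint t}\mathcal C(f)=\ip f{(\mathcal S-\mathcal A)(v\cdot\nabla\varphi)}-\ip J{\nabla\mathcal H^{-1}\nabla^*J}.
\]
The operator $\nabla\mathcal H^{-1}\nabla^*$ is an orthogonal projection, so the last inner product is at most $\|f_\perp\|^2$. A direct calculation gives
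\[
(\mathcal S-\mathcal A)(v\cdot\nabla\varphi)=f_0-r,\qquad r=\sum_{i\ne k}v_iv_k\partial_{ik}\varphi+\sum_i\beta_iv_i\partial_i\varphi .
\]
The function $r$ has zero average over $v$, and its two sums are orthogonal. By \eqref{eq:beta} and $B\ge4$,
\[
\|r\|^2\le4\|\nabla^2\varphi\|^2+(B^2+2)\|\nabla\varphi\|^2\le(B^2+10)\kappa\|f_0\|^2\le2B^2\kappa\|f_0\|^2 .
\]
It follows that
\[
\frac{\dint}{\dint t}\mathcal C(f)\ge\|f_0\|^2-B\sqrt{2\kappa}\,\|f_0\|\|f_\perp\|-\|f_\perp\|^2\ge\tfrac12\|f\|^2-2B^2\kappa\|f_\perp\|^2 .
\]
By \eqref{eq:diss} we also have $\frac{\dint}{\dint t}\|f\|^2\le-2B\|f_\perp\|^2$.

The functional $\mathcal E(f)=\|f\|^2-\mathcal C(f)/(B\kappa)$ lies between $\frac78\|f\|^2$ and $\frac98\|f\|^2$, and it satisfies
\[
\frac{\dint}{\dint t}\mathcal E(f)\le-\frac{\|f\|^2}{2B\kappa}\le-\frac4{9B\kappa}\,\mathcal E(f).
\]
Hence $\|P_tf\|\le\sqrt{9/7}\,e^{-2t/(9B\kappa)}\|f\|$. The proposition follows by density. \qed

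\section{Lower bounds}
\label{app:lower}

If an algorithm is run on a model for which it has no guarantee, we stop it after $Q$ queries and assign it an arbitrary output when it has none.

We use the following standard fact, which is proved by induction on the number of observations. Suppose that linear functionals of a Gaussian vector are observed, each chosen as a function of the earlier observations and of independent randomness. Then the conditional law of the vector is the same Gaussian law as if the functionals had been fixed in advance.

By the \emph{transcript} of a run we mean $X_0$, the internal randomness of the algorithm, and the answers to all its queries.

\subsection{Proof of Proposition \ref{pr:mean}}

Suppose that $Q\le nd/100$. First let $X_0=\theta+\xi$, with $\xi$ an independent standard Gaussian vector, and let $Y$ be the output. Denote this joint law by $\PP$.

Each query reveals at most two linear functionals of one $\theta_j$. Let $\Pi_j$ be the orthogonal projection onto the span of the functionals observed for $\theta_j$, and put $S=I-\frac1n\sum_j\Pi_j$. Then $0\preceq S\preceq I$ and $\tr S\ge d-2Q/n$.

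Given the transcript, $\theta$ is Gaussian with covariance $S(I+S)^{-1}$. This matrix has norm at most $1$ and trace at least $\frac12\tr S\ge0.49d$. The vector $(X_0+Y)/3$ is determined by the transcript, so Chebyshev's inequality gives
\[
|\theta-(X_0+Y)/3|^2\ge0.45d
\]
with probability $1-o(1)$. With $D=Y-\theta$, this reads $|\theta-\xi-D|^2\ge4.05d$.

Define
\[
\mathcal T=\big\{y:\ \big||y-\theta|^2-d\big|\le d^{2/3},\ |\ip\theta{y-\theta}|\le d^{2/3}\big\}.
\]
With probability $1-o(1)$ we have $|\theta-\xi|^2=(2+o(1))d$ and $|\xi|^2=(1+o(1))d$. If also $Y\in\mathcal T$, then $|\theta-\xi-D|^2=(3+o(1))d+2\ip\xi D$. Thus, outside an event of probability $o(1)$,
\begin{equation}
\label{eq:stuck}
Y\in\mathcal T\quad\Longrightarrow\quad\ip\xi D\ge\tfrac12|\xi|^2 .
\end{equation}

Now let $e$ be an independent uniform unit vector, and let $\PP'$ be $\PP$ conditioned on $\ip\xi e\ge20$. This leaves the law of $(\theta_1,\dots,\theta_n,e)$ unchanged. Given these variables, $X_0$ is an $M_0$-warm start as soon as $M_0\ge1/\PP(N\ge20)$. Since $\PP'\le M_0\PP$, the implication \eqref{eq:stuck} also holds with $\PP'$-probability $1-o(1)$.

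Let $D_\perp$ be the component of $D$ orthogonal to $\xi$. Under $\PP'$, given all variables other than $e$, the component of $e$ orthogonal to $\xi$ is rotation invariant in that hyperplane. On $\{Y\in\mathcal T\}$, the conditional second moment of $\ip{D_\perp}e$ is therefore at most $|D|^2/(d-1)\le2$. When the conclusion of \eqref{eq:stuck} holds, $\ip De\ge10+\ip{D_\perp}e$. Hence
\[
\PP'\big(Y\in\mathcal T,\ \ip{Y-\theta}e<5\big)\le\tfrac2{25}+o(1).
\]
An exact draw from $\mathcal N(\theta,I)$ satisfies these two conditions with probability at least $0.99$. For a $\frac1{10}$-sample the probability is at least $0.89$, which is a contradiction. \qed

\subsection{The planted law}

Let $\gamma$ be the standard Gaussian law on $\R^d$, and let $\mathcal Z=\gamma(e^{-W})$. Write $\PP$ for the joint law of the tensors $\Xi_j$ and of $X_0\sim\nu$. The \emph{planted law} $\PP^*$ has density $\mathcal Z/\E\mathcal Z$ with respect to $\PP$.

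Completing the square shows that, under $\PP^*$, the point $X_0$ has the rotation invariant law $\gamma^*\propto e^{a^2|\phi|^2/2}\gamma$, and
\begin{equation}
\label{eq:plant}
\Xi_j=-n^{-1/2}a\,\phi(X_0)+\Xi_j^\circ,
\end{equation}
where the $\Xi_j^\circ$ are standard Gaussian and independent of each other and of $X_0$.

Let $x,x'$ be independent with law $\gamma^*$, and put $\omega=\ip{\hat x}{\hat x'}$. The even moments of $\sqrt d\,\omega$ are at most those of $N$. Since $p\ge4$ and $a^2\le d/8$,
\[
\frac{\E\mathcal Z^2}{(\E\mathcal Z)^2}=\E\,e^{a^2\ip{\phi(x)}{\phi(x')}}\le\E\,e^{a^2\omega^4}\le1+a^2\,\E\big[\omega^4e^{a^2\omega^2}\big]\le1+\frac{Ca^2}{d^2}.
\]
Consequently
\begin{equation}
\label{eq:tv}
\|\PP-\PP^*\|_{\mathrm{TV}}=o(1).
\end{equation}

\subsection{Proof of Lemma \ref{lm:geom}}

(i) Let $H(\omega)=\ip\Xi{\omega^{\otimes p}}$ on the unit sphere, and let $H_*=\sup|H|$. Along any great circle, $H$ is a trigonometric polynomial of degree at most $p$. By Bernstein's inequality, its first and second derivatives along that circle are bounded by $pH_*$ and $p^2H_*$.

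Take a net of the sphere with geodesic mesh $1/(2p)$ and at most $(Cp)^d\le e^{pd}$ points. The first derivative bound shows that $H_*$ is at most twice the maximum of $|H|$ on the net. Each $H(\omega)$ is standard normal, so $H_*\le4\sqrt{pd}$ except with probability $2e^{-pd}$. As $n\le e^{2\ell}$, this bound holds simultaneously for $\Xi,\Xi_1,\dots,\Xi_n$ with probability $1-o(1)$.

Since $W(x)=a\chi(|x|/\sqrt d)H(\hat x)$ vanishes for $|x|\le\sqrt d/4$, we obtain
\[
|\nabla W|\le\frac{CapH_*}{\sqrt d}\le\frac{C\sqrt d}{p^{3/2}},\qquad\|\nabla^2W\|_{\mathrm{op}}\le\frac{Cap^2H_*}d\le\frac C{\sqrt p},
\]
and likewise for each $W_j$. This gives (i) for large $\ell$.

(ii) The density of $\gamma^*$ with respect to $\gamma$ is largest where $|\phi|=1$. Hence $\gamma^*(|\phi|=1)\ge\gamma(|\phi|=1)=1-o(1)$. Under $\PP^*$, given such an $X_0$, equation \eqref{eq:plant} shows that $W(X_0)\sim\mathcal N(-a^2,a^2)$. Since $a\ge\ell$, we have $\PP^*(X_0\in\mathcal G)=1-o(1)$. By \eqref{eq:tv}, $\E\,\nu(\mathcal G)=1-o(1)$, and (ii) follows from Markov's inequality.

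(iii) Assume (i). Integration by parts gives $\nu(x+\nabla W)=0$, so the mean of $\nu$ has norm at most $\sqrt d/p$. The potential of $\nu$ is $\frac12$-strongly convex, so its linear marginals are sub-Gaussian with variance parameter $2$ (Bakry et al., 2014). For every unit vector $e$,
\[
\nu\big(|\ip xe|>2\sqrt d/p\big)\le2e^{-d/(4p^2)} .
\]
Take $e=\hat x'$, and note that $|x|\ge\sqrt d/4$ on $\mathcal G$. \qed

\subsection{Proof of Lemma \ref{lm:info}}

By \eqref{eq:tv} we may work under $\PP^*$. Given $X_0$, a query $(j,x,w)$ reveals the two numbers $\ip{\Xi_j^\circ}{\phi(x)}$ and $\ip{\Xi_j^\circ}{\partial_w\phi(x)}$.

List these $2Q$ functionals in order, and orthonormalise each against the earlier ones with the same index $j$. This yields indices $j_k$ and tensors $e_k$, each of norm one or zero, which are determined before the $k$th observation. When $e_k\ne0$, the variable $\zeta_k=\ip{\Xi^\circ_{j_k}}{e_k}$ is standard normal given the past.

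Given the transcript, $\Xi$ is Gaussian with covariance at most the identity and with mean
\[
\bar\Xi=-a\,\phi(X_0)+\frac1{\sqrt n}\sum_{k=1}^{2Q}\zeta_ke_k .
\]
The sum is a martingale, so its terms are orthogonal in $L^2$, even though tensors $e_k$ with different indices $j_k$ need not be orthogonal. Hence $\E|\bar\Xi|^2\le a^2+2Q/n$. By Markov's inequality, the stated bound on $|\bar\Xi|^2$ holds with probability at least $0.9$.

All query and output points are determined by the transcript. For each of them, $\ip{\Xi-\bar\Xi}{\phi(x)}$ is conditionally a centred Gaussian variable of variance at most one. These variables are all at most $a/8$ in absolute value, except with probability $2(Q+R)e^{-a^2/128}=o(1)$. Finally, $W(x)\le-a^2/4$ means that $\ip\Xi{\phi(x)}\le-a/4$, and then $\ip{\bar\Xi}{\phi(x)}\le-a/8$. \qed

\subsection{Proof of Proposition \ref{pr:many}}

We may assume that $Q\le Rna^2\le e^{3\ell}$. Replace $\widehat\pi$ by the empirical measure of $R$ independent draws from it. This uses no queries, and the mean square error becomes at most $2/R$.

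Let $\mathcal E_0$ be the event in Lemma \ref{lm:geom}, and put $\Phi=\widehat\pi(\phi\,1_{\mathcal G})$. We bound $|\Phi|$ from below and from above.

On $\mathcal E_0$, the guarantee applied to $1_{\mathcal G}$ shows that $\widehat\pi(\mathcal G)\ge\frac12$ with conditional probability at least $0.9$, if $R_0$ is large. When the conclusion of Lemma \ref{lm:info} also holds, $\ip{\bar\Xi}\Phi\le-a/16$. By Cauchy--Schwarz,
\begin{equation}
\label{eq:low}
\E\big[|\Phi|^21_{\mathcal E_0}\big]\ge\frac c{1+Q/(na^2)} .
\end{equation}

For the upper bound, fix a model in $\mathcal E_0$. Let $\Xi'$ be a new standard Gaussian tensor, and consider the test function
\[
f(x)=1_{\mathcal G}(x)\sign\ip{\Xi'}{\hat x^{\otimes p}}.
\]
For $x,x'\in\mathcal G$, the expectation of $f(x)f(x')$ over $\Xi'$ is $\arcsin(s)/\arcsin(1)$, where $s=\ip{\hat x}{\hat x'}^p\in[0,1]$. This number lies between $s/2$ and $s$. Therefore $\E_{\Xi'}\widehat\pi(f)^2\ge\frac12|\Phi|^2$, and by Lemma \ref{lm:geom}(iii),
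\[
\E_{\Xi'}\nu(f)^2\le(8/p)^p+2e^{-d/(4p^2)}\le1/R .
\]
The guarantee holds for each value of $\Xi'$, so
\[
\tfrac12\E|\Phi|^2\le2\,\E|\widehat\pi(f)-\nu(f)|^2+2\,\E\,\nu(f)^2\le6/R .
\]
Together with \eqref{eq:low}, this gives $1+Q/(na^2)\ge cR$. The claim follows for $R_0$ large. \qed

\subsection{Proof of Lemma \ref{lm:gate}}

Assume the conclusions of Lemma \ref{lm:geom}, and note that $|u|\le2\sqrt d$ with probability $1-o(1)$.

\emph{Smoothness.} We have $|\nabla W|/a^2\le p^5/\sqrt d\le1$ and $\|\nabla^2W\|_{\mathrm{op}}/a^2\le1$. The first two derivatives of $\vartheta(-W/a^2)$ are therefore bounded by $C$. On the support of this factor $|x|\ge\sqrt d/4$, so the first two derivatives of $\ip u{\hat x}$ are also bounded by $C$. Hence $\|\nabla^2b\|_{\mathrm{op}}\le Cz^2\log K\le C\ell^2$, and
\[
\|\nabla^2f_j\|_{\mathrm{op}}\le1+\sqrt n/2+C\ell^2\le C_1\ell^2\sqrt n .
\]

\emph{Poincar\'e constant.} By strong convexity, $\nu$ has Poincar\'e and log-Sobolev constants at most $2$. Since $0\le b\le\log K$, the Holley--Stroock perturbation lemma (Bakry et al., 2014) bounds those of $\pi$ by $2K$.

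\emph{Warm start.} We have $\dint\nu/\dint\pi\le\nu(e^b)\le1+K\nu(\ip u{\hat x}>z)$. By \eqref{eq:tail}, the expectation of the right-hand side over $u$ is at most $C$. It is thus at most $M_0$ with probability at least $0.99$, if $M_0$ is large.

\emph{Mass of the hidden mode.} Put $z'=z+1/z$ and $A=\{x\in\mathcal G:\ip u{\hat x}\ge z'\}$. Then $b=\log K$ on $A$, and $\E_u\nu(A)=\nu(\mathcal G)/K=(1-o(1))/K$.

Consider two jointly Gaussian standard variables with correlation $\varrho$, where $|\varrho|\le8/p$. Their joint density is at most $1+o(1)$ times that of two independent centred normal variables with variance $1+8/p$. Since $z'^2/p=o(1)$, the probability that both exceed $z'$ is at most $(1+o(1))/K^2$. By Lemma \ref{lm:geom}(iii) and $K\le e^\ell$,
\[
\E_u\nu(A)^2\le\frac{1+o(1)}{K^2}+2e^{-d/(4p^2)}=\frac{1+o(1)}{K^2}.
\]
Chebyshev's inequality gives $K\nu(A)\ge0.9$ with probability $1-o(1)$. On that event,
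\[
\pi(b>0)\ge\frac{K\nu(A)}{1+K\nu(A)}\ge0.45 .
\]
All four properties thus hold together with probability at least $0.99-o(1)$. \qed

\subsection{Proof of Proposition \ref{pr:gate}}

We may assume that $Q\le Kna^2\le e^{3\ell}$. Let $Y$ be the output. By Lemma \ref{lm:gate} and the guarantee,
\begin{equation}
\label{eq:hit}
\PP(b(Y)>0)\ge0.9\,(0.45-0.1)>0.3 .
\end{equation}

Consider also the \emph{reference run}, which uses the same tensors, the same $X_0$ and the same internal randomness, but queries the model \eqref{eq:land}. This run is independent of $u$. Since $b$ is smooth and nonnegative, $\nabla b=0$ wherever $b=0$. The two runs therefore agree until a point with $b>0$ is queried.

Let $\mathcal P$ be the set of query and output points of the reference run with $W\le-a^2/4$. It has at most $Q+1$ elements. If $b(Y)>0$, then $\ip u{\hat x}>z$ for some $x\in\mathcal P$.

Put $r=\ell^{-3/2}$. Choose a maximal family $x_1,\dots,x_k$ in $\mathcal P$ such that $|\ip{\hat x_i}{\hat x_{i'}}|\le1-r^2/2$ for $i\ne i'$. For such pairs,
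\[
\ip{\phi(x_i)}{\phi(x_{i'})}\le e^{-pr^2/2}\le e^{-\ell^2}\le\frac1{Q+1},
\]
and so $|\sum_i\phi(x_i)|^2\le2k$. On the event of Lemma \ref{lm:info},
\[
\frac{ka}8\le-\Big\langle\bar\Xi,\sum_i\phi(x_i)\Big\rangle\le|\bar\Xi|\sqrt{2k},\qquad\text{so that}\qquad k\le C\Big(1+\frac Q{na^2}\Big).
\]

By maximality, for each $x\in\mathcal P$ there are an index $i$ and a sign such that $|\hat x\pm\hat x_i|\le r$. If $\ip u{\hat x}>z$, then either $|\ip u{\hat x_i}|>z-1/z$ or $|\ip u{\hat x\pm\hat x_i}|\ge1/z$.

Now condition on the tensors and on the reference run, and use \eqref{eq:tail}. The first alternative occurs for some $i$ with probability at most $Ck/K$. Since $1/(zr)\ge\ell/\sqrt2$, the second occurs for some $x\in\mathcal P$ with probability at most $2(Q+1)e^{-\ell^2/4}=o(1)$. Therefore
\[
\PP(b(Y)>0)\le0.1+o(1)+\frac CK\Big(1+\frac Q{na^2}\Big).
\]
For $K_0$ large, this is compatible with \eqref{eq:hit} only if $Q\ge cKna^2$. \qed

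\end{document}
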